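\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,amsfonts}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\X{{\mathbb X}}
\def\Y{{\mathbb Y}}
\def\Z{{\mathbb Z}}
\def\U{{\mathbb U}}
\def\V{{\mathbb V}}
\def\Sb{{\mathbb S}}
\def\M{{\mathcal M}}
\def\Sm{{\mathcal S}}
\def\ii{{\mathrm i}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{On the Lukacs property for polynomials in free random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\X_1,\ldots,\X_n$, $n\ge2$, be free, each of them semicircular or invertible free Poisson, and let $P$ be any self-adjoint non-composite polynomial. We prove that $\V=P(\X_1,\ldots,\X_n)$ can be completed to a free family $\V,\U_2,\ldots,\U_n$ which generates the same von Neumann algebra as $\X_1,\ldots,\X_n$. Thus $W^*(\V)$ is conjugate to a generator subalgebra of the free group factor. We deduce that a non-constant self-adjoint polynomial generates a freely complemented subalgebra exactly when this subalgebra is maximal abelian.
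\end{abstract}
\maketitle

\section{Introduction}
Lukacs \cite{Lukacs} showed that for independent, positive, non-degenerate $X$ and $Y$, the variables $V=X+Y$ and $U=X/(X+Y)$ are independent exactly when $X$ and $Y$ have Gamma laws with a common scale. Since $X=UV$ and $Y=(1-U)V$, the statistic $V$ is then one member of a new system of independent coordinates. Only the formula for $U$ is special to Gamma laws. By Rokhlin's theorem \cite{Rokhlin}, every statistic with atomless conditional laws has an independent complement.

For matrices the role of the Gamma law is taken by the Wishart law \cite{OR,CL}, and in free probability by the free Poisson law \cite{BB,CC}. Szpojankowski \cite{Sz} proved that if $\X,\Y$ are free and free Poisson distributed, with equal jump sizes and total rate greater than one, then $\V=\X+\Y$ is free from $\U=\V^{-1/2}\X\V^{-1/2}$. The free Bernstein theorem \cite{Nica} and the free Matsumoto--Yor property \cite{SzMY} provide other free coordinates. Each of these results rests on an explicit formula, and such formulas are rare. For instance, it is shown in \cite{Sz} that the candidate proposed in \cite{BB} for free gamma variables does not work.

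In free probability the mere existence of $\U$ is a serious question, because there is no Rokhlin theorem. A subalgebra $\mathcal A\subset\M$ is called \emph{freely complemented} if $\M=\mathcal A*\mathcal Q$ for some subalgebra $\mathcal Q$. Popa \cite{Popa} proved that a diffuse abelian subalgebra with this property is maximal amenable, and he asked about the converse in free group factors (see \cite{BDH}). Jekel \cite{Jekel} obtained free complements for small perturbations of a generator by means of triangular transport. Boschert, Davis and Hiatt \cite{BDH} treated algebras reassembled from corners of the generators. The closest result is due to Shlyakhtenko \cite{Sh1,Sh2}, who proved that the group commutator of two free Haar unitaries generates a freely complemented subalgebra. His work followed OpenAI's proof that the free group factors are isomorphic \cite{OA}.

Here we answer the question for all polynomials in free semicircular and invertible free Poisson variables. Call a non-constant polynomial \emph{composite} if it equals $h(P_0)$, where $P_0$ is a non-commutative polynomial and $h$ is a polynomial in one variable of degree at least two. Our main result, Theorem \ref{main}, says that \emph{every self-adjoint non-composite polynomial in $\X_1,\ldots,\X_n$ belongs to a free family of $n$ variables generating $W^*(\X_1,\ldots,\X_n)$.} There is no restriction on the degree or on the size of the coefficients. For example, each of
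\[
\X\Y+\Y\X,\qquad \ii(\X\Y-\Y\X),\qquad \X^2+\Y^2,\qquad \X\Y\X+\Y^3
\]
has a free partner $\U$ together with which it generates $W^*(\X,\Y)$. We do not obtain a formula for $\U$. Composite polynomials are settled in Proposition \ref{composite}.

The proof does not use cumulants. We first show that the Jacobian of $P$ is invertible away from a small part of the spectrum of $\V$. This relies on Vol\v ci\v c's free Bertini theorem \cite{Volcic}, on irreducible linearizations as in \cite{HKV}, and on a factorization in the spirit of \cite{Lehner}. Invertibility produces many automorphisms fixing most of $\V$, which are flows of trace preserving vector fields in the sense of Voiculescu \cite{Cyclo}. We use them to resample the fine spectral structure of $\V$ and to absorb an additional free generator. An approximate intertwining then finishes the proof. The idea of absorbing a generator by a small automorphism, which has a large effect on a complicated element, comes from \cite{OA}, and its use for free complementation from \cite{Sh1,Sh2}. We need a version which fixes $\V$, and we prove it in full.

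Section 2 collects notation and constructs the flows. Section 3 deals with the Jacobian and Section 4 with the automorphisms. The main theorem is proved in Section 5.

\section{Preliminary}
We work in von Neumann algebras with a faithful normal trace $\varphi$; see \cite{NS} for background. Automorphisms preserve $\varphi$, and $E_{\mathcal B}$ is the conditional expectation onto $\mathcal B$. We write $x\approx_\eps y$ if $\|x-y\|_2\le\eps$. An automorphism $\alpha$ \emph{$\eps$-fixes} a set $F$ if $\alpha(x)\approx_\eps x$ for all $x\in F$.

Let $\ell_i$ be the left creation operators on the full Fock space, with vacuum $\Omega$. For $0\le\theta_i<1$ the operators
\begin{equation}\label{fock}
\X_i=\ell_i+\ell_i^*+\theta_i\ell_i\ell_i^*
\end{equation}
are free, and the vacuum state is a faithful trace on the algebra they generate. Their laws $\nu_{\theta_i}$ are given by
\[
\nu_\theta(dx)=\frac{\sqrt{4-(x-\theta)^2}}{2\pi(1+\theta x)}\,dx,\qquad |x-\theta|\le2.
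\]
Up to affine maps, these are the semicircle law and the free Poisson laws with rate $\theta^{-2}>1$. The density is analytic and positive inside its support and vanishes like a square root at both ends. Hence the increasing map which transports $\nu_0$ to $\nu_\theta$ is smooth, with positive derivative, on $[-2,2]$.

Put $R=\C\<x_1,\ldots,x_n\>$, with $x_i^*=x_i$. A non-constant polynomial is \emph{irreducible} if it is not a product of two non-constant polynomials. We use two known results.

\begin{theorem}[\cite{Volcic}]\label{bertini}
If $P\in R$ is non-constant and non-composite, then $P-\lambda$ is irreducible for all but finitely many $\lambda\in\C$.
\end{theorem}

\begin{theorem}[\cite{SS}]\label{ss}
A non-constant self-adjoint polynomial in free, bounded, atomless variables with algebraic Cauchy transforms is atomless and has an algebraic Cauchy transform. In particular its law is absolutely continuous.
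\end{theorem}

Let $\Sb_1,\Sb_2,\ldots$ be free standard semicircular variables and $\M_r=W^*(\Sb_1,\ldots,\Sb_r)$, $2\le r\le\infty$. These algebras are factors. An automorphism of $\M_r$ is always extended by fixing the later generators.

Fix a finite $r$ and write $\M=\M_r$ and $\Sb=\Sb_{r+1}$. In $\M\bar\otimes\M^{op}$, whose trace is also denoted by $\varphi$, we have $(a\otimes b)(c\otimes d)=ac\otimes db$. We put $(a\otimes b)^\dagger=b^*\otimes a^*$ and $(a\otimes b)\#h=ahb$. By freeness $\|T\#\Sb\|_2=\|T\|_2$.

The Wick polynomials $W(w)$, indexed by words $w$ in the letters $1,\ldots,r$, form an orthonormal basis of $L^2(\M)$. Writing $\tilde c$ for the reversal of $c$, we have
\begin{equation}\label{wick}
W(u)W(v)=\sum_{u=u'c,\ v=\tilde cv'}W(u'v').
\end{equation}
The free difference quotients satisfy
\[
\partial_iW(w)=\sum_{w=uiv}W(u)\otimes W(v),\qquad \partial_i^*\big(W(u)\otimes W(v)\big)=W(uiv).
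\]
Let $\Sm_r\subset L^2(\M)$ and $\Sm_r^{(2)}\subset L^2(\M)\otimes L^2(\M)$ consist of the elements whose components of degree $k$ have norms $O(k^{-s})$ for every $s$. We call them \emph{smooth}. Since $W(w)=\sum_{w=uv}\ell_u\ell_{\tilde v}^*$, where $\ell_u$ is the product of creation operators along $u$, an element of bidegree $(k,l)$ satisfies Haagerup's inequality $\|T\|\le(k+1)(l+1)\|T\|_2$. This holds both in $\M\bar\otimes\M^{op}$ and in $\M\bar\otimes\M$.

Thus an element is smooth exactly when its norm distance from the polynomials of degree $k$ is $O(k^{-s})$ for every $s$. It follows that $\Sm_r$ and $\Sm_r^{(2)}$ are $*$-algebras. They are closed under $C^\infty$ functions of self-adjoint elements: approximate both the element and the function by polynomials of degree $k$. The maps $\partial_i$ and $\partial_i^*$ are continuous between these Fr\'echet spaces, so identities proved for polynomials extend to smooth elements.

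A \emph{smooth derivation} is a map $\delta x=\sum_i(\partial_ix)T_i$ with $T_i\in\Sm_r^{(2)}$. It is \emph{real} if $T_i^\dagger=T_i$ for all $i$, and \emph{inner} if $\delta x=(x\otimes1-1\otimes x)\zeta$ for some $\zeta\in\Sm_r^{(2)}$. We have $\delta^*T=\sum_i\partial_i^*(TT_i^*)$, and we put $\xi_\delta=\delta^*(1)$. For $\kappa\in\Sm_r^{(2)}$ the derivation $\delta\kappa:x\mapsto(\delta x)\kappa$ has $\xi_{\delta\kappa}=\delta^*(\kappa^*)$. For real $\delta$ the element $\xi_\delta$ is self-adjoint, and Voiculescu's formula \cite{V5} reads
\begin{equation}\label{voic}
\delta^*(a\otimes b)=a\xi_\delta b-(\mathrm{id}\otimes\varphi)(\delta a)\,b-a\,(\varphi\otimes\mathrm{id})(\delta b).
\end{equation}
For self-adjoint $x$ we have the chain rule $\delta f(x)=f^{[1]}(x\otimes1,1\otimes x)\,\delta x$, where $f^{[1]}$ is the divided difference of $f$.

\begin{lemma}\label{flow}
Let $\delta$ be a real smooth derivation. There is a one-parameter group $(\beta_t)$ of automorphisms of $\M_{r+1}$ whose generator $D$ on $L^2(\M_{r+1})$ satisfies
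\[
Dx=\delta x\#\Sb\quad(x\in\Sm_r),\qquad D\Sb=-\xi_\delta.
\]
We call it the flow of $\delta$.
\end{lemma}
\begin{proof}
Define $D$ on polynomials by these formulas and the Leibniz rule. Then $b_j=D\Sb_j$, $j\le r+1$, are smooth and self-adjoint.

We claim that $\varphi\circ D=0$. Extend $\delta$ by $\delta\Sb=0$. For every polynomial $G$ in $r+1$ variables we have $\varphi(\Sb G)=\varphi(\partial_{r+1}G)$ and $\varphi(\xi_\delta G)=\varphi(\delta G)$. Take $F=y_1\Sb\cdots y_k\Sb$ with polynomials $y_j\in\M$. Apply the first identity to the new letter $\Sb$ in the terms of $\varphi(DF)$ where some $y_j$ is differentiated, and the second identity to the remaining terms. In both cases we get the sum, over all choices of one $y_j$ to which $\delta$ is applied and one letter $\Sb$ to be deleted, of the same product of two traces. The signs are opposite, so $\varphi(DF)=0$. Also $\varphi(Dy)=0$ for polynomials $y\in\M$. Hence $D$ is skew-symmetric.

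If the $T_i$ are polynomials, the equation $\dot y=b(y)$, $y(0)=(\Sb_j)_j$, has a norm analytic local solution, and $\varphi(F(y(t)))=\sum_kt^k\varphi(D^kF)/k!=\varphi(F)$. So the solution keeps its joint law, exists for all times and defines the group. This case is in \cite{Cyclo}.

In general, let $\Pi_m$ be the projection onto degree $m$, and put
\[
c_s=\sum_j\sum_{k>s}(k+1)\|\Pi_kb_j\|_2 .
\]
We claim that
\begin{equation}\label{band}
\|\Pi_{m'}D\Pi_m\|\le\min(m,m')\,c_{|m-m'|}.
\end{equation}
By skew-symmetry we may assume $m'\ge m$. Expand $DW(w)=\sum_{w=ujv}W(u)b_jW(v)$ by \eqref{wick}. Suppose that $\Pi_kb_j$ loses $s_1$ letters on the left and $s_2$ on the right. If all its letters are lost, the resulting degree is less than $m$. Otherwise the degree is $m-1+k-2(s_1+s_2)$, and the term acts on $s_1+s_2+1$ consecutive letters by a matrix of Hilbert--Schmidt norm $\|\Pi_kb_j\|_2$. For given $j,k,m'$ there are at most $m$ positions and $k+1$ pairs $(s_1,s_2)$. This proves \eqref{band}.

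Suppose that $D^*\eta=\pm\eta$, and let $\chi=\sum_m(1-m/K)_+\Pi_m$. Then $\pm\|\chi\eta\|_2^2=\operatorname{Re}\<[D,\chi]\chi\eta,\eta\>$. By \eqref{band}, $\|\Pi_{m'}[D,\chi]\Pi_m\|\le|m-m'|c_{|m-m'|}$, and each of these norms tends to $0$ as $K\to\infty$. Since $\sum_ssc_s<\infty$, dominated convergence gives $\eta=0$. Thus $D$ is essentially skew-adjoint.

Now truncate the $T_i$ by degree. By the Trotter--Kato theorem the corresponding groups of automorphisms converge strongly to $e^{tD}$, which therefore consists of automorphisms. The generator is closed, so its formula extends to $\Sm_r$.
\end{proof}

\section{The Jacobian of a polynomial}
In this section $\X_1,\ldots,\X_n$ are given by \eqref{fock}, $P\in R$ is self-adjoint, non-constant and non-composite, and $\mu$ is the law of $\V=P(\X)$. We assume, as we may, that $P(0)=0$. Let $J_i\in R\otimes R^{op}$ be the difference quotient of $P$ with respect to $x_i$. Then $J_i^\dagger=J_i$ and
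\begin{equation}\label{tele}
\sum_iJ_i(x_i\otimes1-1\otimes x_i)=P\otimes1-1\otimes P.
\end{equation}

\begin{proposition}\label{jac}
For every $\eps>0$ there is a compact set $\Sigma\subset\R$ with $\mu(\Sigma)>1-\eps$ such that
\[
\sum_iJ_i(\X)J_i(\X)^*+\psi(\V)\otimes\psi(\V)
\]
is invertible for every continuous $\psi\ge0$ whose zero set is $\Sigma$.
\end{proposition}

We need two lemmas. A tuple of matrices is called irreducible if it has no non-trivial common invariant subspace.

\begin{lemma}\label{lin}
There are a column $a=(a_1,\ldots,a_k)^T\in R^k$ with $a_1=1$ and Hermitian matrices $A_0,\ldots,A_n$ with the following properties. Put $B_\lambda=A_0-\lambda e_1e_1^*$ and $L_\lambda=B_\lambda+\sum_iA_ix_i$.
\begin{enumerate}
\item $J_i=\sum_{s,t}(A_i)_{st}\,a_s^*\otimes a_t$, and $A_1,\ldots,A_n$ have no common kernel.
\item $L_\lambda a=e_1(P-\lambda)$. Whenever $P-\lambda$ is invertible at a tuple of operators, $L_\lambda^{-1}=a(P-\lambda)^{-1}a^*+(0\oplus K^{-1})$, where $K^{-1}$ is a self-adjoint polynomial matrix.
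\item For real $\lambda\ne0$ the matrix $B_\lambda$ is invertible, and the tuples $(B_\lambda^{-1}A_i)_{i=1}^n$ are pairwise non-similar. If $P-\lambda$ is irreducible, so is the tuple.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d_i$ delete the initial letter of a monomial beginning with $x_i$ and annihilate all other monomials. The span of the polynomials $d_{i_1}\cdots d_{i_s}P$, $s\ge1$, is the smallest space $\mathcal V$ such that all $J_i$ lie in $R\otimes\mathcal V$. It contains $1$. Choose a basis $a$ adapted to the degree, with $a_1=1$ and $a_s(0)=0$ for $s>1$. Then $d_ia=M_ia$ with strictly lower triangular matrices $M_i$. Now (1) follows from $J_i^\dagger=J_i$ and the minimality of $\mathcal V$.

Put $c=\sum_iA_ix_ia-e_1P$. By \eqref{tele}, $\sum_sc_s^*\otimes a_s=\sum_sa_s^*\otimes c_s$. Hence $c=-A_0a$ with $A_0$ Hermitian, that is, $L_\lambda a=e_1(P-\lambda)$. The constant term of this identity shows that $A_0=0\oplus K_0$. Applying $d_i$ shows that $A_i$ and $-A_0M_i$ agree outside the first row. So $K_0$ is invertible by (1), and the lower right corner $K$ of $L_\lambda$ is $K_0$ times a unipotent triangular matrix. For the unipotent matrix $U=(a,e_2,\ldots,e_k)$ we get
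\begin{equation}\label{assoc}
U^*L_\lambda U=(P-\lambda)\oplus K.
\end{equation}
This proves (2) and the invertibility of $B_\lambda$.

By \eqref{assoc}, for any tuple $Y$ of $m\times m$ matrices,
\[
\det\Big(1+\sum_iB_\lambda^{-1}A_i\otimes Y_i\Big)=\det\big(1-P(Y)/\lambda\big).
\]
For large odd $m$ we can choose $Y$ at which the top homogeneous part of $P$ is invertible, since generic matrices form a domain \cite{Amitsur}. Replace $Y$ by $tY$. The leading coefficient in $t$ determines $\lambda^m$, and hence $\lambda$. So the tuples are non-similar.

Finally let $P-\lambda$ be irreducible, and suppose that there is a non-trivial invariant subspace. After a change of basis,
\[
B_\lambda^{-1}L_\lambda=\begin{pmatrix}1&0\\0&L''\end{pmatrix}\begin{pmatrix}L'&*\\0&1\end{pmatrix}=L_1L_2 .
\]
By \eqref{assoc}, $R^k/L_1R^k$ is a quotient $R/I$ of $R^k/L_1L_2R^k\cong R/(P-\lambda)R$. Right ideals of $R$ are free \cite{Cohn}, and $I\oplus R^k\cong R^{k+1}$ by Schanuel's lemma, so $I$ is principal. By irreducibility $I=R$ or $I=(P-\lambda)R$. Hence $L''$ or $L'$ has a polynomial inverse. Its Neumann series terminates, so its linear coefficients are jointly nilpotent. This gives a common left or right null vector of the matrices $B_\lambda^{-1}A_i$, contrary to (1).
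\end{proof}

\begin{lemma}\label{dyson}
On a Borel set of full $\mu$-measure there are Borel functions $g,g_1,\ldots,g_n$ of $\lambda$, with values in invertible matrices, such that
\begin{equation}\label{dy}
g^{-1}=B_\lambda-\sum_iA_ig_iA_i,\qquad g_i^{-1}=g^{-1}+\theta_iA_i .
\end{equation}
Put $N=-\im(g^{-1})$, $C_i^+=-g_iA_i$ and $C_i^-=-g_i^*A_i$. On this set the following hold.
\begin{enumerate}
\item $N>0$, $\sum_i(C_i^\pm)^*NC_i^\pm=N$, and the tuples $C^\pm$ are irreducible.
\item If $(\lambda,\sigma)\ne(\lambda',\sigma')$, where $\sigma,\sigma'$ are signs, then $x=0$ is the only solution of $x=\sum_iC_i^{\sigma'}(\lambda')^*\,x\,C_i^\sigma(\lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\im z>0$ let $g(z)$ be the compression of $L_z(\X)^{-1}$ to $\C^k\otimes\Omega$. Define $g_i(z)$ in the same way after adding $\theta_i$ times the vacuum projection to $\X_i$. Split the Fock space into $\C\Omega$ and the $n$ subspaces of words with a given last letter. The compression of $\X$ to the $i$th subspace is the modified tuple, so the Schur complement formula gives \eqref{dy}.

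By Lemma \ref{lin}(2) these functions have non-negative imaginary parts, and $g_{11}(z)=\varphi((\V-z)^{-1})$. By Fatou's theorem and Theorem \ref{ss}, for $\mu$-almost every $\lambda$ they have finite boundary values with $\im g\ne0$. These still satisfy \eqref{dy}. Using Theorem \ref{bertini}, we discard $0$ and those $\lambda$ for which $P-\lambda$ is reducible.

For $C=C^+$, the equations \eqref{dy} give
\begin{equation}\label{rat}
gA_i=-(1+\theta_iC_i)^{-1}C_i,\qquad gB_\lambda=1+\sum_i(1+\theta_iC_i)^{-1}C_i^2 .
\end{equation}
The same holds for $C^-$ with $g^*$ in place of $g$. So $B_\lambda^{-1}A_i$ is given by a fixed rational expression in $C^\pm$, and $C^\pm$ is irreducible. Next, $N\ge0$, $N\neq0$ and $\im g_i=g_i^*Ng_i=g_iNg_i^*$. Taking imaginary parts in \eqref{dy} gives the identity in (1). It shows that $\ker N$ is invariant, so $N>0$.

For (2), write $C,N$ and $C',N'$ for the data at the two points. The positive map $y\mapsto\sum_iC_iyC_i^*$ preserves $\tr(Ny)$, so it has a non-zero fixed point $\rho\ge0$. By irreducibility $\rho>0$. If $x$ is a solution and $T=(N')^{-1}x$, then expanding the product gives
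\[
\sum_i\tr\big[(C_i'T-TC_i)^*N'(C_i'T-TC_i)\rho\big]=0 .
\]
So a non-zero $T$ would be a similarity between $C$ and $C'$. By \eqref{rat} and Lemma \ref{lin}(3), this forces $\lambda=\lambda'$ and makes $T$ scalar. Then $C^+=C^-$, and \eqref{rat} gives $g=g^*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jac}]
By Lusin's theorem choose $\Sigma$ inside the set of Lemma \ref{dyson} so that $g$ and the $g_i$ are continuous on $\Sigma$. Suppose that the positive operator in the statement is not invertible. Then it is annihilated by a state on $C^*(\ell_1,\ldots,\ell_n)\otimes_{\min}C^*(\X)^{op}$. The GNS vector $\eta\ne0$ of this state satisfies $J_i^*\eta=0$ and $(\psi(\V)\otimes\psi(\V))\eta=0$.

Let $\mathcal C$ be the commutant of the $\ell_i$ and $\ell_i^*$ in this representation. It contains the second tensor factor, and in particular $\Lambda=1\otimes\V$. We omit ``$\otimes1$'' for the first factor. The adjoint of \eqref{tele} gives $\V\eta=\Lambda\eta$, and therefore $\eta=1_\Sigma(\Lambda)\eta$. We restrict everything to the range of $1_\Sigma(\Lambda)$ and evaluate all functions of $\lambda$ at $\Lambda$. The column $\zeta=a(\X)\eta$ satisfies $L_\Lambda(\X)\zeta=0$.

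\textbf{Step 1.} We show that $\zeta=\zeta_++\zeta_-$, where
\begin{equation}\label{waves}
\zeta_\pm=\sum_iC_i^\pm\ell_i\zeta_\pm,\qquad\text{and hence}\qquad \ell_i^*\zeta_\pm=C_i^\pm\zeta_\pm .
\end{equation}
Put $\Gamma_\pm=\sum_iC_i^\pm\ell_i$, $G_+=g^{-1}+\sum_iA_i(\ell_i+\theta_i\ell_i\ell_i^*)$ and $G_-=G_++2\ii N$. Thus $G_-$ is $G_+$ with $g^*$ in place of $g$. From \eqref{dy} and $\ell_i^*\ell_j=\delta_{ij}$ we get
\[
L_\Lambda(\X)=(1-\Gamma_\mp^*)G_\pm .
\]
Define $\zeta_\pm=\pm(2\ii N)^{-1}G_\mp\zeta$. Their sum is $\zeta$, and $\Gamma_\pm^*N\zeta_\pm=N\zeta_\pm$. Since $\Gamma_\pm^*N\Gamma_\pm=N$, expanding the square gives $\|N^{1/2}(\Gamma_\pm\zeta_\pm-\zeta_\pm)\|^2=0$. This is \eqref{waves}.

\textbf{Step 2.} Let $(\lambda,\sigma)\ne(\lambda',\sigma')$. For neighbourhoods $I\ni\lambda$ and $I'\ni\lambda'$ consider the functional
\[
\omega(x)=\<x1_I(\Lambda)\zeta_\sigma,\,1_{I'}(\Lambda)\zeta_{\sigma'}\>,\qquad x\in M_k(\mathcal C).
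\]
By \eqref{waves}, $\omega=\omega\circ\Psi$, where $\Psi(x)=\sum_i\hat C_i'^{\,*}x\hat C_i$. Here $\hat C_i$ is the function of $\Lambda$ equal to $C_i^\sigma$ on $I$ and to the constant $C_i^\sigma(\lambda)$ elsewhere, and $\hat C_i'$ is defined likewise. As $I$ and $I'$ shrink, $\Psi$ converges in norm to the amplification of the map in Lemma \ref{dyson}(2). Hence $1-\Psi$ is invertible, and $\omega=0$, for small $I$ and $I'$.

\textbf{Step 3.} Let $b$ be a row with entries in $\mathcal C$ such that $b\zeta=0$. Consider the vector measure on $\Sigma\times\{+,-\}$ which gives $F\times\{\pm\}$ the value $b1_F(\Lambda)\zeta_\pm$. By Step 2 and compactness, its values on disjoint compact sets are orthogonal. By regularity the same holds for disjoint Borel sets. Its total value is $0$, so it vanishes identically.

Thus $bf(\Lambda)\zeta_\pm=0$ for all bounded Borel functions $f$. Applying the $\ell_i^*$ repeatedly gives $bf(\Lambda)C^\pm_{i_1}\cdots C^\pm_{i_s}\zeta_\pm=0$. By Burnside's theorem and a partition of unity on $\Sigma$, we get $bT\zeta_\pm=0$ for every constant matrix $T$. Taking $T=e_se_1^*$ gives $b_s\eta=0$ for all $s$.

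By Lemma \ref{lin}(1), the equation $J_i^*\eta=0$ has the form $b\zeta=0$, with $b_s=1\otimes\sum_t\overline{(A_i)_{st}}\,a_t^*$. As $i$ and $s$ vary, these operators span a space containing $1\otimes a_1^*=1$. So $\eta=0$, a contradiction.
\end{proof}

\section{Automorphisms which fix a statistic}
Let $\V\in\Sm_n$, $n\ge2$, be self-adjoint with an atomless law $\mu$.

\begin{definition}
A compact set $\Sigma$ is regular for $\V$ if, for some smooth $\psi\ge0$ with zero set $\Sigma$, the element
\[
\Theta=\sum_i(\partial_i\V)(\partial_i\V)^*+\psi(\V)\otimes\psi(\V)
\]
is invertible. We call $\V$ regular if it has regular sets of measure arbitrarily close to $1$.
\end{definition}

Throughout this section $r\ge n$, $\M=\M_r$ and $\Sb=\Sb_{r+1}$. Given a regular set $\Sigma$, put $p=1_\Sigma(\V)$ and $\mathcal A_\Sigma=W^*(\V)p$. The real smooth derivation
\[
\nabla x=\sum_i(\partial_ix)(\partial_i\V)^*\Theta^{-1}
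\]
satisfies $\nabla\V=1-(\psi(\V)\otimes\psi(\V))\Theta^{-1}$.

We call a real smooth derivation $\delta$ \emph{tangent} if $\delta\V\in(\psi(\V)\otimes\psi(\V))\Sm_r^{(2)}$. If $\delta$ is tangent and $\kappa=\kappa^\dagger$ is smooth, then $\delta\kappa$ is tangent. For any real smooth $\delta$, the derivation $x\mapsto\delta x-(\nabla x)(\delta\V)$ is tangent.

\begin{lemma}\label{tangent}
The flow of a tangent derivation fixes every element of $\mathcal A_\Sigma$.
\end{lemma}
\begin{proof}
For $\V_t=\beta_t(\V)$ we have $\dot\V_t=\psi(\V_t)Z_t\psi(\V_t)$ with $\|Z_t\|$ constant. Since $p\psi(\V)=0$,
\[
\|\dot\V_tp\|_2\le C\|\psi(\V_t)p-p\psi(\V)\|_2\le C'\|\V_tp-p\V\|_2 .
\]
Gronwall's inequality gives $\V_tp=p\V$. For a Borel set $B\subset\Sigma$ it follows that $1_B(\V_t)\ge1_B(\V)$. These projections have the same trace, so they are equal.
\end{proof}

\subsection*{Resampling}
A \emph{block system} consists of disjoint compact sets $\Sigma_1,\ldots,\Sigma_m$ with $t_j=\mu(\Sigma_j)>0$, together with a measure isomorphism $h$ from the semicircle law to the Haar measure on the circle. Put $\Sigma_0=\R\setminus\bigcup_{j\ge1}\Sigma_j$. For a self-adjoint $\Y\in\M$ with law $\mu$ and $p_j=1_{\Sigma_j}(\Y)$, let
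\[
H=\sum_{j\ge1}t_j^{-1/2}p_j\Sb p_j,\qquad v(\Y)=p_0+(1-p_0)h(H).
\]
In each corner $p_j$, $j\ge1$, the element $H$ is standard semicircular and $v(\Y)$ is a Haar unitary.

\begin{lemma}\label{twist}
Let $u\in\M$ be a unitary commuting with all $p_j$, with $up_0=p_0$. There is $\sigma_u\in\Aut(\M_{r+1})$ which fixes $\M$ and maps $v(\Y)$ to $v(\Y)u$.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the span of the $p_j$ and $v=v(\Y)-p_0$. The pair $H$, $\Sb'=\Sb-\sum_{j\ge1}p_j\Sb p_j$ is $\mathcal B$-valued semicircular with zero mixed covariance. So its members are free over $\mathcal B$ \cite{Speicher}, and
\[
\M_{r+1}=\M*_{\mathcal B}W^*(\mathcal B,v)*_{\mathcal B}W^*(\mathcal B,\Sb').
\]
The element $v$ commutes with $\mathcal B$, and $v^*v=vv^*=1-p_0$. Given these relations, the trace on the product of the first two factors is determined by the following rule. It vanishes on each word $x_0v^{e_1}x_1\cdots v^{e_l}x_l$ with $l\ge1$, $x_j\in\M$ and $v^{e_j}\in\{v,v^*\}$, provided that $E_{\mathcal B}(x_j)=0$ whenever $e_j\ne e_{j+1}$. The substitution $v\mapsto vu$ preserves the relations and this class of words. So it defines an automorphism, with inverse $v\mapsto vu^*$, which we extend by the identity on the third factor.
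\end{proof}

\begin{proposition}\label{resample}
Let $\V$ be regular, $F\subset\M$ finite and $\eps>0$. There are a block system and $\beta\in\Aut(\M_{r+1})$ such that
\begin{enumerate}
\item $\Sigma_1,\ldots,\Sigma_m$ have diameters at most $\eps$ and lie in one regular set $\Sigma$, and $\mu(\Sigma_0)\le\eps$;
\item $\beta(a)=v(\V)\,a\,v(\V)^*$ for $a\in\mathcal A_\Sigma$;
\item $\beta$ $\eps$-fixes $F$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may take $F=\{\Sb_1,\ldots,\Sb_r\}$. The law of $e^{\ii T\Sb}$ tends to the Haar measure as $T\to\infty$. So we can fix $T>0$ and a measure isomorphism $h$ with $h(\Sb)\approx_{\eps/8}e^{\ii T\Sb}$. Fix also a regular set $\Sigma$ with $\mu(\Sigma)>1-\eps/2$.

Given a small $\eta>0$, cut the spectrum of $\V$ into $O(1/\eta)$ intervals of length $\eta$. In the disjoint interiors of these intervals choose compact subsets $\Sigma_j$ of $\Sigma$ which nearly exhaust its measure. Discard those with $t_j<c\eta$. For a constant $c>0$ depending only on $\eps$ and $\|\V\|$, we obtain (1).

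Let $\iota x=\ii(1\otimes x-x\otimes1)$ and $\delta_0x=\iota x-(\nabla x)(\iota\V)$. The derivation $\delta_0$ is tangent. Since $\xi_\iota=0$ and $(\iota\V)^*=-\iota\V$, we have $\xi_{\delta_0}=\nabla^*(\iota\V)$. Moreover $(p\otimes1)\nabla\V=p\otimes1$ and $(1\otimes p)\nabla\V=1\otimes p$. So the correction terms in \eqref{voic} cancel after compression, and
\begin{equation}\label{comm}
p\,\xi_{\delta_0}\,p=\ii\,p[\xi_\nabla,\V]p .
\end{equation}

Choose smooth functions $0\le\chi_j\le1$ which equal $1$ on $\Sigma_j$, vanish on the other blocks, and are very close to $1_{\Sigma_j}$ in $L^2(\mu)$. Let $(\beta_t)$ be the flow of $\delta_0\kappa$, where
\[
\kappa=\sum_{j\ge1}t_j^{-1/2}\chi_j(\V)\otimes\chi_j(\V).
\]
By Lemma \ref{tangent} it fixes $\mathcal A_\Sigma$. We make two estimates.

First, $\kappa$ is as close in $L^2$ as we wish to $\kappa_0=\sum_{j\ge1}t_j^{-1/2}p_j\otimes p_j$. We have $\kappa_0\#\Sb=H$ and $\|(\iota\V)\kappa_0\|_2\le\eta$. Hence we can arrange that
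\[
s_1:=\max_{i\le r}\|D\Sb_i-\ii[H,\Sb_i]\|_2\le\eta\big(1+\max_i\|\nabla\Sb_i\|\big).
\]

Second, by tangency and the chain rule, $\delta_0\chi_j(\V)$ is annihilated on the left by $p\otimes1$ and by $1\otimes p$. So \eqref{voic} gives $p_j\xi_{\delta_0\kappa}p_j=t_j^{-1/2}p_j\xi_{\delta_0}p_j$. The flow fixes $p_j$ for $j\ge1$, and therefore $DH=-\sum_{j\ge1}t_j^{-1}p_j\xi_{\delta_0}p_j$. Let $\nu$ be the joint spectral measure, at the vector $\xi_\nabla$, of left and right multiplication by $\V$. By \eqref{comm} and $t_j\ge c\eta$,
\[
s_2:=\|DH\|_2\le c^{-1}\,\nu\{(x,y):0<|x-y|\le\eta\}^{1/2}.
\]

Both $s_1$ and $s_2$ tend to $0$ with $\eta$. We have $\|\beta_t(H)-H\|_2\le|t|s_2$. Differentiating $e^{-\ii tH}\beta_t(\Sb_i)e^{\ii tH}$ now yields
\[
\|\beta_{-T}(\Sb_i)-e^{-\ii TH}\Sb_ie^{\ii TH}\|_2\le Ts_1+2T^2s_2 .
\]
Since $v(\V)\approx_{\eps/8}e^{\ii TH}$, the automorphism $\beta=\Ad v(\V)\circ\beta_{-T}$ satisfies (2) and (3) for small $\eta$.
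\end{proof}

\subsection*{Absorption}
Let $g_1,g_2,\ldots$ be independent random unitaries, each equal to $1$ with probability $1/2$ and to each of $e^{\pm\ii\Sb_j}$, $j\le r$, with probability $1/(4r)$. Put $w=g_1\cdots g_m$. The symbol $\E$ denotes classical expectation.

\begin{lemma}\label{words}
Let $\delta$ be a real smooth derivation which is not inner, and let $\Delta=\delta^*\delta$. There are constants $c>0$ and $C$ such that, as $m\to\infty$,
\begin{enumerate}
\item $m^{-1}\E[(\delta w)(\delta w)^*]\to c$ in $L^2$;
\item $\limsup\|m^{-1}\E[(\delta w)^*(a\otimes b)\,\delta w]\|_2\le C|\varphi(a)\varphi(b)|$ for $a,b\in\M$;
\item $\E\|m^{-1}\Delta w-cw\|_2^2\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $Q=\E\Ad g_1$ is a positive contraction of $L^2(\M)$ whose fixed vectors are scalar. So $Q^j\to\varphi$ strongly.

The positive element $\Pi=\E[g_1\otimes g_1^*]$ has norm $\varrho<1$. Otherwise, almost invariant vectors would give a state on $B(L^2(\M))$ vanishing on all commutators with the $\Sb_j$. As $[\ell_j^*,\Sb_j]=1-\ell_j\ell_j^*$, this state would take the value $2$ at the projection $\ell_1\ell_1^*+\ell_2\ell_2^*$. Consequently, a product $h$ of $s$ steps satisfies
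\begin{equation}\label{gap}
\|\E[h\otimes h^*]\|_2\le\varrho^s,\qquad \E|\varphi(yh)|^2\le\varrho^s\|y\|_2^2 .
\end{equation}

Let $w_{<j}$ and $w_{>j}$ be the products of the steps before and after $g_j$. Then $\delta w=\sum_jY_j$, where $Y_j=(w_{<j}\otimes w_{>j})\delta g_j$. For $l=j+s+1$ put $h=g_{j+1}\cdots g_{l-1}$ and $Z=w_{<j}\otimes w_{>l}$. Then
\[
Y_j=Z(1\otimes g_l)(1\otimes h)\,\delta g_j,\qquad Y_l=Z(g_j\otimes1)(h\otimes1)\,\delta g_l .
\]

(1) The element $(1\otimes h)T(h^*\otimes1)$ is the product of $T$ and $h^*\otimes h$ in $\M\bar\otimes\M$, and smooth $T$ are bounded in that algebra. Take $T=\delta g_j(\delta g_l)^*$ and average over $h$ using \eqref{gap}. For $j\le l$ we obtain
\[
\E[Y_jY_l^*]=(Q^{j-1}\otimes Q^{m-l})G_{l-j},\qquad \|G_s\|_2\le C\varrho^s,
\]
where $G_s$ does not depend on $j$ or $m$. Summing, we get (1) with some scalar $c=\lim m^{-1}\E\|\delta w\|_2^2$.

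To see that $c>0$, put
\[
\zeta=(\Pi-1)^{-1}\E[(1\otimes g_1^*)\delta g_1],\qquad \delta'x=\delta x-(x\otimes1-1\otimes x)\zeta .
\]
Then $\E[(1\otimes g_1^*)\delta'g_1]=0$. Hence
\[
(1\otimes w^*)\delta'w=\sum_j(w_{<j}\otimes w_{<j}^*)(1\otimes g_j^*)\delta'g_j
\]
is a sum of martingale differences. Since $\delta w-\delta'w$ is bounded, $c=\E\|\delta'g_1\|_2^2$. If this were $0$, the chain rule would give $\delta'\Sb_j=0$ for all $j$, and $\delta$ would be inner.

(2) In $\E[Y_j^*(a\otimes b)Y_l]$, averaging over $Z$ replaces $a\otimes b$ by $Q^{j-1}a\otimes Q^{m-l}b$. This tends to $\varphi(a)\varphi(b)$ in $L^2$ as $j$ and $m-l$ grow. Averaging over $h$ involves only expressions $\E[a'h\otimes b'h^*]$, whose $L^2$ norms are at most $\|a'\|\|b'\|\varrho^s$. So each term is $O(\varrho^s\|a\|\|b\|)$, and its limit has norm at most $C\varrho^s|\varphi(a)\varphi(b)|$. Dominated convergence gives (2).

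(3) For smooth $x_1,\ldots,x_m$ and $Dx=\delta x\#\Sb$ we have
\begin{equation}\label{leib}
\Delta(x_1\cdots x_m)=\sum_jx_{<j}(\Delta x_j)x_{>j}-2\sum_{j<l}x_{<j}\,E_\M\big[(Dx_j)x_{j+1}\cdots x_{l-1}(Dx_l)\big]\,x_{>l}.
\end{equation}
Indeed, for polynomial data $\Delta=-E_\M D^2$ by the skew-symmetry of $D$, and the general case follows by continuity.

For fixed smooth $T$ and $T'$, the map $h\mapsto E_\M[(T\#\Sb)h(T'\#\Sb)]$ is Hilbert--Schmidt on $L^2(\M)$. Its kernel is the product of $T$ and the flip of $T'$. By \eqref{gap} and \eqref{leib},
\[
(\Delta w)w^*=\sum_{j\le l}w_{<j}\,F_{l-j}(g_j,\ldots,g_l)\,w_{<j}^*,\qquad \E\|F_s\|_2^2\le C\varrho^s .
\]
Apply the mean ergodic theorem to the isometry $F\mapsto g_1F(g_2,g_3,\ldots)g_1^*$ of the space of square integrable $L^2(\M)$-valued random variables. An invariant $F$ satisfies $\E[F\,|\,g_1,\ldots,g_j]=\Ad(g_1\cdots g_j)\,\E F$. So $\E F$ is fixed by $Q$, and $F$ is a constant scalar. Hence $m^{-1}(\Delta w)w^*$ converges in mean square to a scalar. This scalar is $c$, because $\<\Delta w,w\>=\|\delta w\|_2^2$.
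\end{proof}

\begin{proposition}\label{absorb}
Let $\Sigma$ be regular with $\mu(\Sigma)>0$. Let $F\subset\M_n$ and $G\subset\M_{r+1}$ be finite and $\eps>0$. There is $\gamma\in\Aut(\M_{r+1})$ which fixes $\mathcal A_\Sigma$, $\eps$-fixes $F$, and is such that every element of $G$ lies within $\eps$ of $\gamma(\M_n)$ in $L^2$.
\end{proposition}
\begin{proof}
By induction on $r$ it suffices to prove this with $\M=\M_r$ in place of $\M_n$. Approximating the elements of $G$ by polynomials and enlarging $F$, we may then take $G=\{\Sb\}$.

\textbf{Step 1.} One of the tangent derivations $\delta_ix=\partial_ix-(\nabla x)(\partial_i\V)$ is not inner. Suppose instead that $\delta_ix=(x\otimes1-1\otimes x)\zeta_i$ for all $i$. We have $(p\otimes1)\delta_i\V=0$, and $\V\otimes1-1\otimes\V$ is injective because $\mu$ has no atoms. So $(p\otimes1)\zeta_i=0$, and
\[
\partial_i\Sb_j=(\nabla\Sb_j)(\partial_i\V)+(\Sb_j\otimes1-1\otimes\Sb_j)\big((1-p)\otimes1\big)\zeta_i .
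\]
The left side is the $r\times r$ identity matrix. The right side has von Neumann rank at most $1+\varphi(1-p)<2$, a contradiction. Fix a non-inner tangent $\delta$, and let $c$ be as in Lemma \ref{words}. Below, $C$ denotes constants depending only on $\delta$.

\textbf{Step 2.} Let $q,q'\in\M$ be orthogonal projections of trace $1/N$, and put $e=q\otimes q'+q'\otimes q$. We claim that for every finite $F'\subset\M$ and every $\eta>0$ there are $x\in\M$ and an automorphism $\gamma$ fixing $\mathcal A_\Sigma$ such that
\begin{equation}\label{piece}
\|\gamma(x)-e\#\Sb\|_2\le CN^{-2},\qquad \gamma\ \text{ $\eta$-fixes }\ F'\cup\{\Sb-e\#\Sb\}.
\end{equation}
We may assume that $F'$ consists of polynomials. Choose smooth self-adjoint contractions $a,a'$ very close to $q,q'$ in $L^2$, and put $\tilde e=a\otimes a'+a'\otimes a$. Let $z$ be uniform on $\{1,\ii\}$ and independent of $w$. For each of the finitely many outcomes $\omega$ of $(z,g_1,\ldots,g_m)$, with probability $\pi_\omega$, put $x_\omega=z\,awa'+\bar z\,a'w^*a$. With independent standard real Gaussians $n_\omega$, define
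\[
x=\sum_\omega n_\omega\sqrt{\pi_\omega}\,x_\omega,\qquad Y=(cm)^{-1/2}\delta x=\sum_\omega n_\omega Y_\omega .
\]
A sesquilinear expression in $x$ has the same mean as the corresponding expression in $x_\omega$.

Up to an error which is bounded in norm, $\delta x_\omega$ is the sum of $z(a\otimes a')\delta w$ and its image under $\dagger$. Since $\E z^2=0$, Lemma \ref{words} gives
\[
\E[YY^*]\to a^2\otimes a'^2+a'^2\otimes a^2,\qquad \limsup_m\|\E[Y^*Y]\|_2\le C\varphi(a^2)\varphi(a'^2).
\]
The formula for fourth moments of Gaussians yields
\[
\E\|YY^*-\E[YY^*]\|_2^2\le2\sum_{\omega,\omega'}\|Y_\omega Y_{\omega'}^*\|_2^2=2\,\|\E[Y^*Y]\|_2^2 .
\]
By \eqref{leib}, $\|\Delta(awa')-a(\Delta w)a'\|_2=O(1+\|\delta w\|_2)$. So Lemma \ref{words}(3) gives $\E\|(cm)^{-1}\Delta x-x\|_2^2\to0$. Finally, $\E\|x-\tilde e\#x\|_2^2$ is small, uniformly in $m$, when $a,a'$ are close to $q,q'$.

Fix any $\eta'<N^{-2}$. Choose $a,a'$ first and then $m$ large. By Markov's inequality there is a realization of $x$ with
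\[
\|Y\|_2\le C,\qquad \|YY^*-\tilde e\|_2\le CN^{-2},\qquad (cm)^{-1}\Delta x\approx_{\eta'}x\approx_{\eta'}\tilde e\#x .
\]
Let $(\beta_t)$ be the flow of the tangent derivation $\delta\kappa$, where $\kappa=(cm)^{-1/2}Y^*$. Its generator satisfies
\[
Dx=YY^*\#\Sb,\qquad D\Sb=-(cm)^{-1}\Delta x,
\]
and $\|Dy\|_2\le C\|\delta y\|m^{-1/2}$ for $y\in\Sm_r$. We apply the last bound to $a$, $a'$ and the elements of $F'$. For $\tilde\Sb=\tilde e\#\Sb$ and large $m$ we obtain
\[
\|D(\Sb-\tilde\Sb)\|_2\le C\eta',\qquad \|D(x+\ii\tilde\Sb)+\ii(x+\ii\tilde\Sb)\|_2\le CN^{-2}.
\]
Hence $\beta_{\pi/2}(x+\ii\tilde\Sb)$ lies within $CN^{-2}$ of $\tilde\Sb-\ii x$. Taking self-adjoint parts, we see that $\gamma=\beta_{\pi/2}$ satisfies \eqref{piece} if $\eta'$ and $\|\tilde e-e\|_2$ are small enough.

\textbf{Step 3.} Write $1=q_1+\ldots+q_N$ with projections $q_i\in\M$ of trace $1/N$. Let $e_1,\ldots,e_K$, $K=\binom N2$, correspond to the pairs of these projections. Apply Step 2 successively to get $(x_s,\gamma_s)$ for $e_s$, with $F'=F\cup\{q_1,\ldots,q_N,x_1,\ldots,x_{s-1}\}$. For $s'\ne s$ the automorphism $\gamma_s$ moves $e_{s'}\#\Sb=e_{s'}\#(\Sb-e_s\#\Sb)$ by $O(\eta)$.

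Put $\gamma=\gamma_1\cdots\gamma_K$. Up to errors which tend to $0$ with $\eta$ for fixed $N$, it fixes $F$ and the $q_i$, and $\|\gamma(x_s)-e_s\#\Sb\|_2\le CN^{-2}$ for all $s$. Let $E=E_{\gamma(\M)}$. It commutes with multiplication by the $\gamma(q_i)$, so, up to such errors,
\[
\|\Sb-E\Sb\|_2^2=\sum_s\|(1-E)(e_s\#\Sb)\|_2^2+\Big\|(1-E)\sum_iq_i\Sb q_i\Big\|_2^2\le\frac{C}{N^2}+\frac1N .
\]
It remains to take $N$ large and then $\eta$ small.
\end{proof}

\section{The Lukacs property of polynomials}
We first combine resampling and absorption for an arbitrary regular statistic.

\begin{theorem}\label{abstract}
Let $n\ge2$ and let $\V\in\Sm_n$ be self-adjoint, atomless and regular. There is a trace preserving isomorphism $\Phi:\M_n\to\M_\infty$ with $\Phi(W^*(\V))=W^*(\Sb_1)$.
\end{theorem}
\begin{proof}
Let $\Z$ be the increasing function of $\Sb_1$ which has the law $\mu$ of $\V$. It generates $W^*(\Sb_1)$. We say that an automorphism \emph{matches} a block system if it maps $1_{\Sigma_j}(\V)$ to $1_{\Sigma_j}(\Z)$ for all $j\ge0$.

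Consider a block system, and form $v(\Z)$ using $\Sb_{k+1}$. There is $\alpha\in\Aut(\M_{k+1})$ which fixes $\Sb_2,\ldots,\Sb_{k+1}$ and equals $\Ad v(\Z)$ on $W^*(\Z)$. Indeed, if $\mathcal B$ is spanned by the $1_{\Sigma_j}(\Z)$, then
\[
\M_{k+1}=W^*(\Z)*_{\mathcal B}W^*(\mathcal B,\Sb_2,\ldots,\Sb_{k+1}),
\]
and $v(\Z)$ lies in the second factor and commutes with $\mathcal B$. So we can take $\alpha=\Ad v(\Z)\circ(\mathrm{id}*\Ad v(\Z)^*)$. The norm $\|\alpha(\Z)-\Z\|$ is at most the largest diameter of $\Sigma_1,\ldots,\Sigma_m$. Therefore $\alpha$ is as close to the identity as we wish on any given finite set, once these diameters are small.

Put $\eps_k=2^{-k}$. For $k\ge n$ we construct the following objects:
\begin{itemize}
\item a finite set $F_k\subset\M_n$ of elements of norm at most $2$;
\item a block system $\mathfrak b_k$ with diameters at most $\eps_k$ and $\mu(\Sigma_0)\le\eps_k^2$;
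\item the automorphism $\beta_k\in\Aut(\M_{k+1})$ of Proposition \ref{resample} for $\mathfrak b_k$, which $\eps_k$-fixes $F_k$, and the automorphism $\alpha_k$ described above;
\item an automorphism $\Phi_k$ of $\M_k$ which matches $\mathfrak b_k$.
\end{itemize}
We start with $F_n=\{\Sb_1,\ldots,\Sb_n\}$, Proposition \ref{resample} and an inner $\Phi_n$. Suppose that stage $k$ is complete. The order of the next choices is essential.

\textbf{(a)} Apply Proposition \ref{absorb} to the regular set containing the blocks of $\mathfrak b_k$. We get $\gamma_k\in\Aut(\M_{k+1})$ which $\eps_k$-fixes $F_k$, and elements $y_{k,i}\in\M_n$ with
\[
\gamma_k(y_{k,i})\approx_{\eps_k}\beta_k^{-1}\Phi_k^{-1}(\Sb_i),\qquad 2\le i\le k .
\]
Taking conditional expectations, we may assume $\|y_{k,i}\|\le2$. Add these elements to $F_k$ to form $F_{k+1}$.

\textbf{(b)} Choose $\mathfrak b_{k+1}$ and $\beta_{k+1}$ by Proposition \ref{resample}. Take the blocks so small that $\alpha_{k+1}$ $\eps_{k+1}$-fixes the elements
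\[
z_{k,i}=\alpha_k^{-1}\Phi_k(\Sb_i),\qquad i\le n .
\]

\textbf{(c)} Let $\Sigma_j$ denote the sets of $\mathfrak b_k$, and let $B$ run over the sets of $\mathfrak b_{k+1}$, including its remainder. Since $\Phi_k$ matches $\mathfrak b_k$ and $\M_k$ is a factor, there is a unitary $u\in\M_k$ as in Lemma \ref{twist}, for $\Y=\Z$, such that
\[
u\,\Phi_k\big(1_{B\cap\Sigma_j}(\V)\big)\,u^*=1_{B\cap\Sigma_j}(\Z)\qquad\text{for all $B$ and all }j\ge1 .
\]
We also have $\Phi_k(v(\V))=v(\Z)$. So $\alpha_k^{-1}\sigma_u\Phi_k\beta_k\gamma_k$ maps $1_{B\cap\Sigma_j}(\V)$ to
\[
\alpha_k^{-1}\big(v(\Z)1_{B\cap\Sigma_j}(\Z)v(\Z)^*\big)=1_{B\cap\Sigma_j}(\Z),\qquad j\ge1 .
\]
The pieces $B\cap\Sigma_0$ can then be matched by a unitary $u'\in\M_{k+1}$ which equals $1$ outside the corner $1_{\Sigma_0}(\Z)$. Thus
\[
\Phi_{k+1}=\Ad u'\circ\alpha_k^{-1}\sigma_u\Phi_k\beta_k\gamma_k
\]
matches $\mathfrak b_{k+1}$, and the construction is complete.

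The estimates do not depend on $u$ and $u'$. Indeed, $\sigma_u$ fixes $\M_k$, and $\|u'-1\|_2\le2\eps_k$, so $\Ad u'$ moves any element of norm at most $2$ by at most $8\eps_k$. Recalling that $\alpha_k$ fixes $\Sb_i$ for $i\ge2$, we get
\begin{equation}\label{est}
\Phi_{k+1}(x)\approx_{10\eps_k}\alpha_k^{-1}\Phi_k(x)\quad(x\in F_k),\qquad \Phi_{k+1}(y_{k,i})\approx_{9\eps_k}\Sb_i .
\end{equation}
For $i\le n$, \eqref{est} and (b) show that both $\Phi_{k+1}(\Sb_i)$ and $\Phi_{k+2}(\Sb_i)$ lie within $21\eps_k$ of $z_{k,i}$. So the $\Phi_k$ converge on $\M_n$, pointwise in $L^2$, to a trace preserving embedding $\Phi:\M_n\to\M_\infty$. The matching gives $\Phi(\V)=\Z$.

For $l>k$ and $2\le i\le k$, \eqref{est} gives
\[
\|\Phi_{l+1}(y_{k,i})-\Sb_i\|_2\le\|\Phi_l(y_{k,i})-\Sb_i\|_2+10\eps_l .
\]
Hence $\Phi(y_{k,i})\approx_{19\eps_k}\Sb_i$. The range of $\Phi$ therefore contains $\Z$ and every $\Sb_i$ with $i\ge2$, so $\Phi$ is onto.
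\end{proof}

\begin{remark}
The variable $\V=\Sb_1$ is regular, because $\partial_1\Sb_1=1$. So Theorem \ref{abstract} contains the isomorphism $\M_n\cong\M_\infty$, which is due to \cite{OA}.
\end{remark}

We can now prove the main result.

\begin{theorem}\label{main}
Let $n\ge2$ and let $\X_1,\ldots,\X_n$ be free, each of them either non-degenerate semicircular or free Poisson with rate greater than $1$. Let $P$ be a self-adjoint, non-constant, non-composite polynomial, and put $\V=P(\X_1,\ldots,\X_n)$. Then there are self-adjoint $\U_2,\ldots,\U_n$ such that $\V,\U_2,\ldots,\U_n$ are free and
\[
W^*(\V,\U_2,\ldots,\U_n)=W^*(\X_1,\ldots,\X_n).
\]
The $\U_j$ can be given any compactly supported atomless laws. Moreover, an automorphism of $W^*(\X_1,\ldots,\X_n)$ maps $W^*(\X_1)$ onto $W^*(\V)$.
\end{theorem}
\begin{proof}
Affine changes of the variables preserve the assumptions on $P$, so we may assume that $\X_i$ has law $\nu_{\theta_i}$. Realize $\X_i=f_i(\Sb_i)$, where $f_i$ is smooth and $f_i'>0$ on $[-2,2]$. Then $W^*(\X_1,\ldots,\X_n)=\M_n$ and $\V\in\Sm_n$. By Theorem \ref{ss}, $\V$ has no atoms. The chain rule gives
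\[
\partial_i\V=J_i(\X)\,f_i^{[1]}(\Sb_i\otimes1,1\otimes\Sb_i),
\]
and the second factor is invertible. So $\V$ is regular by Proposition \ref{jac}.

Let $\Phi$ and $\Phi'$ be the isomorphisms of Theorem \ref{abstract} for $\V$ and for $\Sb_1$. The automorphism $\Phi^{-1}\Phi'$ of $\M_n$ maps $W^*(\X_1)=W^*(\Sb_1)$ onto $W^*(\V)$. For $\U_j$ take the image under this automorphism of a generator of $W^*(\Sb_j)$ with the required law.
\end{proof}

A polynomial whose top homogeneous part is not a multiple of a proper power is non-composite. This covers the examples of Section 1. For composite polynomials the conclusion can fail, and we finish by showing exactly when it does.

\begin{proposition}\label{composite}
Let $\X_1,\ldots,\X_n$ be as in Theorem \ref{main} and let $P$ be any non-constant self-adjoint polynomial. Then $P=h(P_0)$, where $h$ is a real polynomial and $P_0$ is self-adjoint and non-composite. The following conditions are equivalent:
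\begin{enumerate}
\item $W^*(P(\X))$ is freely complemented in $W^*(\X_1,\ldots,\X_n)$;
\item $W^*(P(\X))$ is maximal abelian in this algebra;
\item $h$ is injective on a set of full measure for the law of $P_0(\X)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Bergman's theorem \cite{Bergman}, the centralizer of $P$ in $R$ is $\C[P_0]$ for some $P_0$. This $P_0$ is non-composite, since $P_0=h_1(P_1)$ puts $P_1$ in the centralizer. The centralizer is closed under $*$, so $P_0^*$ is an affine function of $P_0$. We can therefore take $P_0$ self-adjoint, and then $h$ is real.

Condition (3) says that $W^*(P(\X))=W^*(P_0(\X))$. It implies (1) by Theorem \ref{main}. A freely complemented diffuse abelian subalgebra is maximal abelian \cite{Popa}, so (1) implies (2). Finally (2) implies (3), because $W^*(P_0(\X))$ is abelian and contains $P(\X)$.
\end{proof}

\end{document}
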